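\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,mathtools,tikz}
\usetikzlibrary{arrows.meta}
\usepackage{hyperref}
\allowdisplaybreaks
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\II}{II}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\dd}{\mathsf d}
\newcommand{\bb}{\mathsf b}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
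\numberwithin{equation}{section}

\begin{document}
\title{Eigenvalues on convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a closed convex hypersurface of $\R^n$, $n\geq3$, whose
principal curvatures are at least one. We prove that, unless $\Sigma$ is a unit
sphere, every positive eigenvalue of its Hodge Laplacian, in every degree, is
strictly larger than the corresponding eigenvalue of the unit sphere. The same
holds for the squared Dirac operator and for the Steklov problem on the enclosed
domain. In degree zero this solves the eigenvalue comparison problem of Colding
and Minicozzi for these hypersurfaces, in all dimensions and without symmetry
assumptions.

We also prove the opposite comparison for the Hodge and Steklov spectra when a
unit ball rolls freely inside the hypersurface, which need not be convex.

As an application, Yau's sharp dimension bound for harmonic functions of
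polynomial growth holds, with rigidity, when the tangent cone at infinity is
unique and is the cone over a hypersurface of the first kind.
\end{abstract}
\subjclass[2020]{Primary 58J50; Secondary 35P15, 53C21, 53C24, 53C40}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Eigenvalues are repeated according to multiplicity and numbered from $0$. If
$A$ has discrete spectrum $\lambda_0(A)\leq\lambda_1(A)\leq\cdots$, we write
\[
N_A^{<}(\Lambda):=\#\{j:\lambda_j(A)<\Lambda\},\qquad
\cN_A(\Lambda):=\#\{j:\lambda_j(A)\leq\Lambda\}.
\]

\begin{notation}[Geometric and spectral conventions]
Throughout, $n\geq3$, and $\Omega\subset\R^n$ is a bounded connected open set
with smooth boundary $\Sigma$. We denote by $\nu$ the outer unit normal, by
$\II$ the second fundamental form, by $\kappa_1,\ldots,\kappa_{n-1}$ the
principal curvatures, and by $H$ their sum. The unit sphere $\Sp$ has
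$\kappa_j=1$. The $L^2$ norms on $\Omega$ and $\Sigma$ are $\|\cdot\|_\Omega$
and $\|\cdot\|_\Sigma$.

The eigenvalues of the Hodge Laplacian on $p$-forms on $\Sigma$ are
$\lambda_j^p(\Sigma)$, and $\lambda_j:=\lambda_j^0$. The Steklov eigenvalues
of $\Omega$ are $\sigma_j(\Omega)$, and $\mathbb B^n$ is the unit ball.
\end{notation}

For a complete manifold $M^n$ with $\Ric\geq0$, let $\mathscr H_k(M)$ be the
space of harmonic functions growing at most like the $k$-th power of the
distance. Yau \cite{Yau} asked whether
\begin{equation}\label{eq:Yau}
\dim\mathscr H_k(M^n)\leq\dim\mathscr H_k(\R^n),\qquad k=1,2,\ldots .
\end{equation}
Colding and Minicozzi \cite{CM} proved a bound of the correct order $k^{n-1}$.
Recent examples \cite{OA1,OA2} show that \eqref{eq:Yau} can fail. On a metric
cone, \eqref{eq:Yau} is a statement about the spectrum of the cross-section, and
this leads to the following problem; see \cite[p.~261]{CM} and
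\cite[Conjecture~3]{Mil}.

\begin{question}\label{q:CM}
Which closed manifolds $X^{n-1}$ with $\Ric\geq n-2$ satisfy
\begin{equation}\label{eq:CM}
\lambda_j(X)\geq\lambda_j(\Sp)\qquad\text{for all }j\geq1?
\end{equation}
When does equality force $X$ to be the unit sphere?
\end{question}

For surfaces there is a complete answer.

\begin{theorem}[Lin--Wang--Xu {\cite[Theorem~1.8]{LWX}}]\label{thm:LWX}
A smooth metric on $S^2$ with Gaussian curvature at least $1$ satisfies
\eqref{eq:CM}, and equality for one $j\geq1$ holds only for the unit round
metric.
\end{theorem}

\begin{remark}\label{rem:history}
Ding, Ge and Li \cite{DGL} proved the opposite comparison on $S^2$ when the
curvature is at most $1$. Both proofs use a ladder of Cauchy--Riemann operators,
whose kernels have the round multiplicities by the Riemann--Roch theorem.

When $\dim X\geq3$, the Ricci bound does not imply \eqref{eq:CM}; see
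\cite{Don,Ar,LWX}. The comparison holds for rotationally symmetric metrics
\cite[Theorem~6.5]{LWX}. Aryan, Han and Zhu \cite{AHZ} used the inverse mean
curvature flow of convex hypersurfaces of the unit \emph{sphere} to construct
measure-preserving contractions. Such a map implies \eqref{eq:CM}, by
\cite{Mil}. That argument concerns functions, and it does not compare the
spectra of forms or spinors.
\end{remark}

We treat hypersurfaces of Euclidean space. Our main result holds in every
dimension and for forms of every degree.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^n$ be convex, and assume that the principal curvatures of
$\Sigma$ are at least $1$. Then
\begin{equation}\label{eq:main}
\lambda_j^p(\Sigma)\geq\lambda_j^p(\Sp),\qquad 0\leq p\leq n-1,\quad j\geq0.
\end{equation}
If equality holds for one pair $(p,j)$ with $\lambda_j^p(\Sp)>0$, then $\Sigma$
is a unit sphere.
\end{theorem}

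The first positive eigenvalues in \eqref{eq:main} are covered by the theorems
of Lichnerowicz and Gallot--Meyer \cite{GM}; see also Raulot--Savo \cite{RS}.
Theorem~\ref{thm:main} extends these bounds to the whole spectrum. Two other
classical spectra obey the same comparison.

\begin{theorem}\label{thm:SD}
Under the assumptions of Theorem~\ref{thm:main}, let $D_\Sigma$ be the Dirac
operator of $\Sigma$. Then
\begin{align}
\sigma_j(\Omega)&\geq\sigma_j(\mathbb B^n),&&j\geq1,\label{eq:Steklov}\\
\lambda_j(D_\Sigma^2)&\geq\lambda_j(D_{\Sp}^2),&&j\geq0.\label{eq:Dirac}
\end{align}
Equality in any one of these inequalities forces $\Omega$ to be a unit ball.
\end{theorem}

\begin{remark}
For $j=1$, \eqref{eq:Steklov} is the Euclidean case of Escobar's conjecture
\cite{Es}. It was proved by Payne \cite{Pa} in the plane and by Xia and Xiong
\cite{XX} in all dimensions. For $j=0$, \eqref{eq:Dirac} is contained in the
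work of Hijazi, Montiel and Zhang \cite{HMZ}. Intrinsic comparison questions for
the Dirac spectrum are studied in \cite{QSW}.
\end{remark}

We say that \emph{a unit ball rolls freely inside} $\Omega$ if every point of
$\Sigma$ lies on the boundary of an open unit ball contained in $\Omega$. This
condition reverses the comparison, and it imposes no convexity or topological
restriction.

\begin{theorem}\label{thm:upper}
If a unit ball rolls freely inside $\Omega$, then
\[
\lambda_j^p(\Sigma)\leq\lambda_j^p(\Sp),\qquad
\sigma_j(\Omega)\leq\sigma_j(\mathbb B^n)
\]
for all $p$ and $j$. If $\lambda_j^p(\Sigma)=\lambda_j^p(\Sp)>0$ for one pair
$(p,j)$, then $\Omega$ is a unit ball.
\end{theorem}

By Blaschke's rolling theorem \cite{Bl}, a convex domain with $\kappa_j\leq1$
satisfies this hypothesis. After scaling, we obtain sharp bounds on both sides
for every ovaloid.

\begin{cor}\label{cor:two-sided}
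If $\Omega$ is convex and $0<a\leq\kappa_i\leq b$ for all $i$, then for all $p$
and $j$,
\[
a^2\lambda_j^p(\Sp)\leq\lambda_j^p(\Sigma)\leq b^2\lambda_j^p(\Sp),\qquad
a\,\sigma_j(\mathbb B^n)\leq\sigma_j(\Omega)\leq b\,\sigma_j(\mathbb B^n).
\]
\end{cor}

Theorem~\ref{thm:main} answers the counting question
\cite[Question~1.5]{LWX} for our hypersurfaces. It has the following consequence
for \eqref{eq:Yau}.

\begin{theorem}\label{thm:Yau}
Let $M^n$ be complete, with $\Ric\geq0$ and maximal volume growth. Assume that
its tangent cone at infinity is unique, and that the cross-section is isometric
to a hypersurface as in Theorem~\ref{thm:main}. Then \eqref{eq:Yau} holds. If
$M$ is not isometric to $\R^n$, then
\[
\dim\mathscr H_k(M)\leq\dim\mathscr H_{k-1}(\R^n),\qquad k=1,2,\ldots .
\]
\end{theorem}

\begin{remark}[Scope]\label{rem:scope}
Our hypotheses are extrinsic. We do not decide whether \eqref{eq:CM} follows
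from the intrinsic bound $\sec\geq1$ when $\dim X\geq3$, since the proof uses the
flatness of $\Omega$. For $n=3$ the inequalities \eqref{eq:main} follow from
Theorem~\ref{thm:LWX}.

In higher dimensions our class differs from the class of hypersurfaces of the
unit sphere. If $n\geq5$ and $\Sigma$ also immerses isometrically in
$\mathbb S^n$, then at every point at least $n-2$ of its principal curvatures
coincide \cite{dCD}.
\end{remark}

The lower bounds all come from one inequality, Theorem~\ref{thm:ladder}. Let
$\omega$ be a harmonic function, a closed and coclosed form, or a harmonic
spinor on $\Omega$. Suppose that its boundary values are orthogonal to the
polynomial solutions of the same equation of degree less than $r$. Then
\begin{equation}\label{eq:key-intro}
r\int_\Sigma|\omega|^2\leq\int_\Omega|\nabla\omega|^2 .
\end{equation}
The number of orthogonality conditions is exactly the number of round
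eigenvalues below the relevant threshold. Thus polynomials supply the
multiplicities that the Riemann--Roch theorem supplies on $S^2$.

To prove \eqref{eq:key-intro}, we solve one coupled Neumann problem for $r$
fields, one for each Taylor degree. A weighted Bochner formula on each level
gives a three-term recursion, which terminates at the top level.

The idea of a terminating ladder comes from \cite{LWX}. Estimating a dual
problem by a Bochner formula is H\"ormander's method \cite{Ho}, and Bochner
formulas with coefficients in a flat bundle go back to Matsushima and Murakami
\cite{MM}. The weight $V$ below is that of Xia and Xiong \cite{XX}, whose theorem
is the scalar case $r=1$ of \eqref{eq:key-intro}. Our use of its powers is close
to Nguyen's proof of dimensional Brascamp--Lieb inequalities \cite{Ng}.

Section~\ref{sec:abstract} isolates the algebra and the recursion. The rest of
the paper has three parts.
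\begin{enumerate}
\item[Part 1.] Sections~\ref{sec:systems}--\ref{sec:equality} verify the
algebraic hypothesis for the three equations, prove \eqref{eq:key-intro}, and
determine its equality case.
\item[Part 2.] Sections~\ref{sec:Hodge} and~\ref{sec:SD} combine
\eqref{eq:key-intro} with formulas of Reilly type. They prove
Theorems~\ref{thm:main} and~\ref{thm:SD}.
\item[Part 3.] Section~\ref{sec:upper} runs the ladder in the other direction
and proves Theorem~\ref{thm:upper}. Section~\ref{sec:Yau} proves
Theorem~\ref{thm:Yau}.
\end{enumerate}

\subsection*{Dependence of the main results}
\begin{center}
\begin{tikzpicture}[
 box/.style={draw,rounded corners,align=center,text width=3.3cm,
 minimum height=0.85cm,font=\scriptsize},
 arr/.style={-{Latex[length=2mm]},thick}]
\node[box] (A) at (-4.1,0) {Sections~\ref{sec:abstract}, \ref{sec:systems}\\
 algebra and recursion};
\node[box] (B) at (4.1,0) {Section~\ref{sec:weights}\\ weights and Bochner formula};
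\node[box] (C) at (0,-1.2) {Theorem~\ref{thm:ladder}\\ ladder inequality};
\node[box] (U) at (4.1,-2.6) {Theorem~\ref{thm:upper}\\ upper bounds};
\node[box] (S) at (-4.1,-2.6) {Theorem~\ref{thm:SD}\\ Steklov and Dirac};
\node[box] (M) at (0,-2.6) {Theorem~\ref{thm:main}\\ Hodge Laplacian};
\node[box] (Y) at (0,-4) {Theorem~\ref{thm:Yau}\\ harmonic functions};
\draw[arr] (A)--(C); \draw[arr] (B)--(C); \draw[arr] (B)--(U);
\draw[arr] (C)--(S); \draw[arr] (C)--(M); \draw[arr] (M)--(Y);
\end{tikzpicture}
\end{center}

\section{The abstract ladder mechanism}\label{sec:abstract}

Nothing in this section refers to the domain. All vector spaces are real. A
Hermitian space is regarded as a real space, with the real part of its inner
product.

\begin{notation}
Let $E_0$ be a finite-dimensional inner product space. Let $\cP_m$ be the space
of $E_0$-valued homogeneous polynomials of degree $m$ in $y\in\R^n$. We use the
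Fischer product
\[
\ip{y^\alpha e}{y^\beta e'}=\alpha!\,\delta_{\alpha\beta}\ip{e}{e'}.
\]
In this section and the next, $\partial_i=\partial/\partial y_i$. Multiplication
by $y_i$ is the adjoint of $\partial_i$, so that
\begin{equation}\label{eq:Fischer}
\sum_i|\partial_iP|^2=m|P|^2,\qquad \sum_i|y_iP|^2=(m+n)|P|^2,\qquad P\in\cP_m.
\end{equation}
For $w=(w_1,\ldots,w_n)\in\cP_m^n$, put
\[
q(w):=\sum_iy_iw_i,\qquad g(w):=\sum_i\partial_iw_i,\qquad
T(w):=\sum_{i,k}\ip{\partial_iw_k}{\partial_kw_i}.
\]
The relation $\partial_iy_k=y_k\partial_i+\delta_{ik}$ gives
\begin{equation}\label{eq:T}
T(w)=|q(w)|^2-|w|^2.
\end{equation}
\end{notation}

\begin{definition}\label{def:system}
A \emph{ladder system} is a sequence of subspaces $E_m\subset\cP_m$, $m\geq0$,
with $E_0=\cP_0$, such that for all $m\geq1$:
\begin{enumerate}
\item the elements of $E_m$ are harmonic, and $\partial_iE_m\subset E_{m-1}$;
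\item if $w\in E_m^n$ and $q(w)\perp E_{m+1}$, then
\begin{equation}\label{eq:A}
|q(w)|^2\leq|w|^2+\frac{|g(w)|^2}{n+m-1}.
\end{equation}
\end{enumerate}
We write $E_{<r}:=\bigoplus_{m<r}E_m$. A smooth map
$\omega:\overline\Omega\to E_0$ is a \emph{solution} if its Taylor coefficients
\[
\omega^{(m)}(x):=\frac1{m!}\Big(\sum_iy_i\partial_{x_i}\Big)^m\omega(x)
\]
belong to $E_m$ for all $m$ and $x$.
\end{definition}

By (1), $E_{<r}$ is invariant under translations. It consists of the polynomial
solutions of degree less than $r$.

For $w\in E_m^n$, let $\Pi w$ be the orthogonal projection of $q(w)$ to
$E_{m+1}$. Thus $\Pi$ is the adjoint of $\nabla_y:E_{m+1}\to E_m^n$. Set
\[
w^\circ:=w-\frac1{m+1}\nabla_y\Pi w .
\]

\begin{lemma}\label{lem:algebra}
For a ladder system and $w\in E_m^n$, we have $g(w)=g(w^\circ)$ and
\begin{equation}\label{eq:split}
|w|^2=\frac{|\Pi w|^2}{m+1}+|w^\circ|^2.
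\end{equation}
If $m\geq1$, then
\begin{equation}\label{eq:Tbound}
T(w)\leq\frac m{m+1}|\Pi w|^2+\frac{|g(w)|^2}{n+m-1}.
\end{equation}
\end{lemma}

\begin{proof}
Put $Q=\Pi w/(m+1)$. Euler's formula gives $q(\nabla_yQ)=\Pi w$. Hence
$q(w^\circ)\perp E_{m+1}$ and $w^\circ\perp\nabla_yQ$. Now \eqref{eq:split}
follows from \eqref{eq:Fischer}, and $g(\nabla_yQ)=\Delta_yQ=0$. By
\eqref{eq:T},
\[
T(w)=|\Pi w|^2-\frac{|\Pi w|^2}{m+1}+|q(w^\circ)|^2-|w^\circ|^2 .
\]
Apply \eqref{eq:A} to $w^\circ$.
\end{proof}

\begin{lemma}[Terminating recursion]\label{lem:recursion}
Let $r\geq1$. Let $t_m,\mathfrak d_m\geq0$ for $0\leq m\leq r-1$, and put
$t_r=0$. Assume that
\begin{align}
\mathfrak d_0+(2r-1)t_0-t_1&\leq F,\label{eq:rec0}\\
\mathfrak d_m+\bigl(2(r-m)-1\bigr)t_m-t_{m+1}&\leq(r-m)^2t_{m-1},
\qquad1\leq m\leq r-1.\label{eq:recm}
\end{align}
Then $rt_0\leq F$, and $t_m\leq(r-m)t_{m-1}$ for $1\leq m\leq r-1$. Moreover,
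$\mathfrak d_m\leq(r-1)!\,(F-rt_0)$ for $0\leq m\leq r-1$.
\end{lemma}

\begin{proof}
Put $e_0=F-rt_0$ and $e_m=(r-m)t_{m-1}-t_m$ for $1\leq m\leq r$. Then $e_r=0$,
and the hypotheses become
\[
e_0\geq e_1+\mathfrak d_0,\qquad (r-m)e_m\geq e_{m+1}+\mathfrak d_m\quad
(1\leq m\leq r-1).
\]
Downward induction gives $e_m\geq0$ for all $m$. Upward induction then gives the
bound for $\mathfrak d_m$.
\end{proof}

\begin{lemma}\label{lem:count}
If $\cN_A(\Lambda)\leq N_B^<(\Lambda)$ for all $\Lambda>0$, then
$\lambda_j(A)>\lambda_j(B)$ whenever $\lambda_j(B)>0$. If $B$ is unbounded, it is
enough to assume the inequality when $\Lambda$ is a positive eigenvalue of $B$.
\end{lemma}

\begin{proof}
For $\Lambda=\lambda_j(B)>0$ we get $\cN_A(\Lambda)\leq j$, which means that
$\lambda_j(A)>\Lambda$. For the last assertion, replace $\Lambda$ by the smallest
eigenvalue of $B$ that is at least $\Lambda$. This does not change $N_B^<$ and
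does not decrease $\cN_A$.
\end{proof}

\part{The polynomial ladder}

\section{Three ladder systems}\label{sec:systems}

\begin{prop}\label{prop:systems}
Each of the following is a ladder system.
\begin{enumerate}
\item[(a)] $E_0=\R$, and $E_m$ consists of the harmonic polynomials in $\cP_m$.
\item[(b)] $E_0$ is the spinor module of $\R^n$, and $E_m$ is the kernel in
$\cP_m$ of the Dirac operator $\cD=\sum_ie_i\cdot\partial_i$.
\item[(c)] $E_0=\Lambda^p\R^n$ with $1\leq p\leq n-1$, and $E_m=E_m^p$ consists
of the closed and coclosed forms in $\cP_m$.
\end{enumerate}
\end{prop}

The solutions are the harmonic functions, the spinors with $\cD\omega=0$, and
the closed and coclosed $p$-forms, respectively.

\begin{proof}
Only \eqref{eq:A} needs proof. Let $w\in E_m^n$, and write $q=q(w)$ and
$g=g(w)$. Assume that $q\perp E_{m+1}$. Put
\[
s:=m-1,\qquad \tau:=2s+n.
\]
Then $g\in E_s$, $\Delta q=2g$, and $n+m-1=s+n\leq\tau$. In each case we compute
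$|q|^2$ exactly, and we bound $|w|^2$ from below by Bessel's inequality.

\textbf{Step (1)}: harmonic polynomials. The polynomial $|y|^2g/\tau$ has
Laplacian $2g$ and is orthogonal to $E_{m+1}$. Hence it equals $q$, and
$|q|^2=2|g|^2/\tau$. The vector $(y_ig)_i$ has squared norm $(s+n)|g|^2$, and its
product with $w$ is $|g|^2$. Therefore $|w|^2\geq|g|^2/(s+n)$, and \eqref{eq:A}
follows.

\textbf{Step (2)}: spinors. Clifford multiplication is skew-adjoint, with
$e_ie_k+e_ke_i=-2\delta_{ik}$. The adjoint of $\cD$ is $-y\cdot$, and
$\cD y+y\cD=-(2j+n)$ on $\cP_j$. Put
\[
\alpha:=\cD q=\sum_ie_i\cdot w_i,\qquad \alpha_0:=\alpha-\frac2\tau\,y\cdot g .
\]
Since $\cD\alpha=-2g$, we have $\cD\alpha_0=0$. The polynomial
\[
-\frac{y\cdot\alpha_0}{\tau+2}+\frac{|y|^2g}{\tau}
\]
is orthogonal to $E_{m+1}$, and $\cD$ maps it to $\alpha$. Hence it equals $q$.
Pairing it with $q$ gives
\[
|q|^2=\frac{|\alpha_0|^2}{\tau+2}+\frac{2|g|^2}\tau .
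\]
The vectors $(-e_i\cdot\alpha_0)_i$ and $(y_ig)_i$ are orthogonal, because
$\ip{\alpha_0}{y\cdot g}=0$. Their squared norms are $n|\alpha_0|^2$ and
$(s+n)|g|^2$. Their products with $w$ are $|\alpha_0|^2$ and $|g|^2$. Thus
\[
|w|^2\geq\frac{|\alpha_0|^2}{n}+\frac{|g|^2}{s+n},
\]
and \eqref{eq:A} follows.

\textbf{Step (3)}: forms, computation of $|q|^2$. The Hodge star preserves all
the quantities in \eqref{eq:A}, so we may assume that $p\leq n/2$. Let $\iota_i$
be contraction with $e_i$, and put
\[
\dd:=\sum_ie_i\wedge\partial_i,\qquad \bb:=\sum_i\iota_i\partial_i .
\]
Their adjoints are $\iota_y$ and $y\wedge$. On $j$-forms with coefficients of
degree $h$,
\begin{gather*}
\dd\,\iota_y+\iota_y\dd=h+j,\qquad \bb\,(y\wedge)+(y\wedge)\,\bb=h+n-j,\\
\dd\,(y\wedge)=-(y\wedge)\,\dd,\qquad \bb\,\iota_y=-\iota_y\bb .
\end{gather*}
Put $a:=s+p$ and $b:=s+n-p$. Then $a+b=\tau$ and $b\geq\tau/2$. The forms
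\[
\alpha:=\dd q=\sum_ie_i\wedge w_i,\qquad \beta:=\bb q=\sum_i\iota_iw_i
\]
satisfy $\bb\alpha=\dd\beta=g$. Since $\bb(y\wedge g)=bg$ and
$\dd\iota_yg=ag$, both
\[
\alpha_0:=\alpha-\frac{y\wedge g}b,\qquad \beta_0:=\beta-\frac{\iota_yg}a
\]
are annihilated by $\dd$ and by $\bb$. We claim that
\begin{equation}\label{eq:q-forms}
q=\frac{\iota_y\alpha_0}{a+2}+\frac{y\wedge\beta_0}{b+2}
+x_1\,\iota_y(y\wedge g)+x_2\,y\wedge\iota_yg,
\end{equation}
where
\[
x_1:=\frac{1+1/b}{\tau+2},\qquad x_2:=\frac{1+1/a}{\tau+2}.
\]
Indeed, the right side of \eqref{eq:q-forms} is orthogonal to $E_{m+1}$. Its
images under $\dd$ and $\bb$ are
\[
\alpha_0+\bigl((a+2)x_1-ax_2\bigr)y\wedge g=\alpha,\qquad
\beta_0+\bigl((b+2)x_2-bx_1\bigr)\iota_yg=\beta .
\]
The difference of the two sides therefore lies in $E_{m+1}\cap E_{m+1}^\perp$.
Pairing \eqref{eq:q-forms} with $q$ gives
\begin{equation}\label{eq:q2}
|q|^2=\frac{|\alpha_0|^2}{a+2}+\frac{|\beta_0|^2}{b+2}+(x_1+x_2)|g|^2 .
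\end{equation}

\textbf{Step (4)}: forms, the lower bound for $|w|^2$. Consider
\[
v_i^1:=\iota_i\alpha_0,\qquad v_i^2:=e_i\wedge\beta_0,\qquad
v_i^3:=y_ig-\frac{\iota_y(e_i\wedge g)}{a+1}.
\]
Their products with $w$ are $|\alpha_0|^2$, $|\beta_0|^2$ and $|g|^2$. For the
last one we used $\dd w_i=0$.

The three vectors are mutually orthogonal. For $v^1$ and $v^2$ this follows from
$\iota_i\iota_i=0$. Also, $\sum_ie_i\wedge v_i^3$ is a multiple of $y\wedge g$,
which is orthogonal to $\alpha_0$, and $\sum_i\iota_iv_i^3$ is a multiple of
$\iota_yg$, which is orthogonal to $\beta_0$.

We have $|v^1|^2=(p+1)|\alpha_0|^2$ and $|v^2|^2=(n-p+1)|\beta_0|^2$. Since
$\dd(y_ig)=e_i\wedge g$ and $|\iota_y(e_i\wedge g)|^2=(a+1)|e_i\wedge g|^2$,
\[
|v^3|^2=\Big(s+n-\frac{n-p}{a+1}\Big)|g|^2=\frac{(s+n+1)a}{a+1}|g|^2 .
\]
Consequently,
\begin{equation}\label{eq:w2}
|w|^2\geq\frac{|\alpha_0|^2}{p+1}+\frac{|\beta_0|^2}{n-p+1}
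+\frac{1+1/a}{s+n+1}|g|^2 .
\end{equation}
Now $a+2\geq p+1$, $b+2\geq n-p+1$, and $x_2\leq(1+1/a)/(s+n+1)$. Moreover,
$b\geq\tau/2$ gives $x_1\leq1/\tau\leq1/(s+n)$. Comparing \eqref{eq:q2} with
\eqref{eq:w2} proves \eqref{eq:A}.
\end{proof}

\section{Weights and the Bochner formula}\label{sec:weights}

From now on $\partial_i=\partial/\partial x_i$, and derivatives in $y$ are
written $\partial_{y_i}$. Repeated indices $i,k$ are summed.

For $z\in\Sigma$, put $c(z):=z-\nu(z)$, and let $B_z$ be the open unit ball
centered at $c(z)$. We consider two conditions:
\[
\text{(O)}\quad\Omega\subset B_z\ \text{ for all }z\in\Sigma;\qquad\qquad
\text{(I)}\quad B_z\subset\Omega\ \text{ for all }z\in\Sigma .
\]
Condition (I) says that a unit ball rolls freely inside $\Omega$. By Blaschke's
theorem \cite{Bl}, (O) holds when $\Omega$ is convex and all $\kappa_j\geq1$.

Let $\rho$ be the distance to $\Sigma$. On $\overline\Omega$, define
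$V:=\rho-\rho^2/2$ where $\rho\leq1$, and $V:=1/2$ elsewhere. This function is
smooth near $\Sigma$, and on $\Sigma$,
\begin{equation}\label{eq:Vboundary}
V=0,\qquad\nabla V=-\nu,\qquad-\nabla^2V=\II+\nu\otimes\nu .
\end{equation}

\begin{lemma}\label{lem:weight}
Assume {\rm(O)} or {\rm(I)}. There is a collar $\mathcal C$ of $\Sigma$ with the
following property. For each $\eta\in(0,1)$ there is
$V_\eta\in C^\infty(\overline\Omega)$ which is positive in $\Omega$, equals $V$
on $\mathcal C$, and satisfies $|V_\eta-V|\leq\eta$ and
\[
-\nabla^2V_\eta\geq(1-\eta)I\ \text{ in case \rm(O)},\qquad
-\nabla^2V_\eta\leq(1+\eta)I\ \text{ in case \rm(I)}.
\]
\end{lemma}

\begin{proof}
Let $z$ be a point of $\Sigma$ nearest to $x\in\Omega$. If $\rho(x)\leq1$, then
$|x-c(z)|=1-\rho(x)$.

In case (O), every center $c=c(z')$ satisfies $\rho(x)\leq1-|x-c|$. Hence
\[
V(x)=\min_{z'\in\Sigma}\tfrac12\bigl(1-|x-c(z')|^2\bigr).
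\]
In case (I), the set $C=\{c\in\Omega:\rho(c)\geq1\}$ contains all the centers,
and $|x-c|\geq1-\rho(x)$ for $c\in C$. Hence
\[
V(x)=\max_{c\in C}\tfrac12\bigl(1-|x-c|^2\bigr).
\]
These formulas extend $V$ to $\R^n$. The function $V+|x|^2/2$ is concave in case
(O) and convex in case (I). Thus the mollifications $V^\delta$ satisfy the
required Hessian bound with $\eta=0$.

Fix $\chi\in C_c^\infty(\Omega;[0,1])$ such that $V$ is smooth near the support
of $1-\chi$ in $\overline\Omega$. Put $V_\eta=\chi V^\delta+(1-\chi)V$. As
$\delta\to0$, $V^\delta$ tends to $V$ uniformly, and in $C^2$ on the closure of
$\{0<\chi<1\}$. A sufficiently small $\delta$ gives all the assertions.
\end{proof}

\begin{lemma}\label{lem:Bochner}
Let $W=(W_1,\ldots,W_n)$ be smooth on $\overline\Omega$, with components in an
inner product space. Put $D=\partial_iW_i$ and $W_\nu=\nu_iW_i$, and let $W^T$ be
the tangential part of $W$. If $\varpi\in C^\infty(\overline\Omega)$ is constant
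on $\Sigma$, then
\begin{align}
\int_\Omega\varpi\ip{\partial_iW_k}{\partial_kW_i}
={}&\int_\Omega\Big(\varpi|D|^2+2\ip{\partial_i\varpi\,W_i}{D}
+\partial_i\partial_k\varpi\,\ip{W_i}{W_k}\Big)
-\int_\Sigma\partial_\nu\varpi\,|W_\nu|^2\nonumber\\
&+\int_\Sigma\varpi\Big(2\ip{\nabla^\Sigma W_\nu}{W^T}-\II(W^T,W^T)
-H|W_\nu|^2\Big).\label{eq:Bochner}
\end{align}
\end{lemma}

\begin{proof}
It is enough to treat real components. The field
$Z_k=W_i\partial_iW_k-W_kD$ has divergence $\partial_iW_k\partial_kW_i-D^2$. Two
integrations by parts give
\[
\int_\Omega\varpi\Div Z=\int_\Sigma\bigl(\varpi Z_\nu
-W_\nu\,\partial_k\varpi\,W_k\bigr)
+\int_\Omega\bigl(\partial_i\partial_k\varpi\,W_iW_k+2\,\partial_i\varpi\,W_iD\bigr).
\]
On $\Sigma$ we have $\nabla\varpi=(\partial_\nu\varpi)\nu$ and
\[
Z_\nu=\ip{\nabla^\Sigma W_\nu}{W^T}-W_\nu\Div_\Sigma W^T-\II(W^T,W^T)-HW_\nu^2 .
\]
Integrate the term containing $\Div_\Sigma$ by parts on $\Sigma$.
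\end{proof}

\section{The ladder inequality}\label{sec:ladder}

In this section and the next, $\Omega$ is convex, all $\kappa_j\geq1$, and
$(E_m)$ is a ladder system.

\begin{theorem}\label{thm:ladder}
Let $r\geq1$, and let $\omega$ be a solution such that
\begin{equation}\label{eq:orth}
\int_\Sigma\ip{\omega}{P}=0\qquad\text{for all }P\in E_{<r}.
\end{equation}
Then
\begin{equation}\label{eq:ladder}
r\,\|\omega\|_\Sigma^2\leq\|\nabla\omega\|_\Omega^2 .
\end{equation}
If equality holds and $\|\omega\|_\Sigma\neq0$, then $\Omega$ is a unit ball.
\end{theorem}

Fix $\eta\in(0,1)$, and put
\[
U:=\frac{V_\eta+\eta}{1-\eta},\qquad S:=-\nabla^2U .
\]
Then $U>0$ on $\overline\Omega$ and $S\geq I$. On $\Sigma$ we have
$U=\eta/(1-\eta)$ and $\partial_\nu U=-1/(1-\eta)$.

Consider tuples $\phi=(\phi_0,\ldots,\phi_{r-1})$ with $\phi_m:\Omega\to E_m$,
and put $\phi_m=0$ for $m\geq r$. Define $W_m=W_m(\phi):\Omega\to E_m^n$ by
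\begin{equation}\label{eq:W}
W_{m,i}:=\partial_i\phi_m-\partial_{y_i}\phi_{m+1}.
\end{equation}
In particular $W_r=0$. The field $W_m$ measures the failure of $\phi_{m+1}$ to be
the Taylor coefficient that follows $\phi_m$.

\begin{lemma}[The dual problem]\label{lem:dual}
If \eqref{eq:orth} holds, there is a tuple $\phi$, smooth on $\overline\Omega$,
such that
\begin{align}
\Div W_0&=0,& W_{0,\nu}&=\omega\ \text{ on }\Sigma,\label{eq:EL0}\\
\Div(U^mW_m)&=-(r-m)U^{m-1}\Pi W_{m-1},& W_{m,\nu}&=0\ \text{ on }\Sigma,
\label{eq:ELm}
\end{align}
for $1\leq m\leq r-1$.
\end{lemma}

\begin{proof}
Put $c_m=(r-1-m)!/(r-1)!$, so that $c_0=1$ and $c_{m-1}=(r-m)c_m$. On $H^1$
tuples consider the form
\[
\mathcal E(\phi,\psi):=\sum_{m=0}^{r-1}c_m\int_\Omega U^m\ip{W_m(\phi)}{W_m(\psi)} .
\]
The quantity $\mathcal E(\phi,\phi)+\|\phi\|_\Omega^2$ is equivalent to the
squared $H^1$ norm.

If $\mathcal E(\phi,\phi)=0$, then $\Phi(x,y)=\sum_m\phi_m(x)(y)$ satisfies
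$\partial_{x_i}\Phi=\partial_{y_i}\Phi$ for all $i$. Hence $\Phi(x,y)=P(x+y)$
with $P\in E_{<r}$, and $\phi_0=P$. By \eqref{eq:orth} and the Fredholm
alternative, there is $\phi$ with
\[
\mathcal E(\phi,\psi)=\int_\Sigma\ip{\omega}{\psi_0}\qquad\text{for all }\psi .
\]
This is the weak form of \eqref{eq:EL0}--\eqref{eq:ELm}. Each component of
$\phi$ solves a scalar Neumann problem whose data are of lower order in $\phi$.
Elliptic regularity therefore shows that $\phi$ is smooth on $\overline\Omega$.
\end{proof}

For this solution and $0\leq m\leq r-1$, define
\[
D_m:=\Div W_m,\qquad g_{m+1}:=g(W_{m+1}),\qquad
B_{m,ik}:=\partial_iW_{m,k}-\partial_{y_i}W_{m+1,k}.
\]
Substituting \eqref{eq:W} shows that $B_{m,ik}$ is symmetric in $i,k$. Its trace
is $D_m-g_{m+1}$. Since $D_0=0$, we interpret $|D_m|^2/m$ as $0$ when $m=0$. By
the Cauchy--Schwarz inequality,
\begin{align}
\Xi_m&:=|B_m|^2+\frac{|D_m|^2}m-\frac{|g_{m+1}|^2}{n+m}\nonumber\\
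&\ \geq\frac{|D_m-g_{m+1}|^2}n+\frac{|D_m|^2}m-\frac{|g_{m+1}|^2}{n+m}\geq0 .
\label{eq:Xi}
\end{align}
Finally, put $t_r=0$ and
\begin{gather*}
t_m:=\frac1{m+1}\int_\Omega U^m|\Pi W_m|^2,\qquad
\mathfrak d_m:=\frac1{m+1}\int_\Omega U^{m+1}\Xi_m+\int_\Omega U^m|W_m^\circ|^2,\\
F_\eta:=\frac{\|\omega\|_\Sigma^2+\eta\|\nabla^\Sigma\omega\|_\Sigma^2}{1-\eta}.
\end{gather*}
Here $\nabla^\Sigma$ acts on each Euclidean component of $\omega$.

\begin{prop}\label{prop:recursion}
These numbers satisfy \eqref{eq:rec0} and \eqref{eq:recm}, with $F=F_\eta$.
\end{prop}

\begin{proof}
Put
\[
L_m:=\int_\Omega U^{m+1}\Big(\ip{\partial_iW_{m,k}}{\partial_kW_{m,i}}
+\frac{|D_m|^2}m\Big)+(m+1)\int_\Omega U^m|W_m|^2 .
\]
We bound $L_m$ from above by the Bochner formula and from below by the algebra of
Section~\ref{sec:abstract}.

\textbf{Step (1)}: the upper bound for $m=0$. Apply Lemma~\ref{lem:Bochner} with
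$\varpi=U$, and use \eqref{eq:EL0}. Since $\II\geq I$,
\[
2\ip{\nabla^\Sigma\omega}{W_0^T}-\II(W_0^T,W_0^T)-H|\omega|^2
\leq|\nabla^\Sigma\omega|^2 .
\]
Together with $S\geq I$, this gives
\begin{equation}\label{eq:L0}
L_0\leq F_\eta .
\end{equation}

\textbf{Step (2)}: the upper bound for $m\geq1$. Apply Lemma~\ref{lem:Bochner}
with $\varpi=U^{m+1}$. The boundary terms are nonpositive, because
$W_{m,\nu}=0$. With $X=U^{-1}\partial_iU\,W_{m,i}$, the interior integrand on the
right of \eqref{eq:Bochner} is
\[
U^{m+1}\Big(|D_m|^2+2(m+1)\ip X{D_m}+m(m+1)|X|^2\Big)-(m+1)U^mS(W_m,W_m).
\]
The expression in large parentheses equals
\[
\frac{m+1}m|D_m+mX|^2-\frac{|D_m|^2}m .
\]
By \eqref{eq:ELm}, $U(D_m+mX)=-(r-m)\Pi W_{m-1}$. Since $S\geq I$, we obtain
\begin{equation}\label{eq:Lm}
L_m\leq\frac{m+1}m(r-m)^2\int_\Omega U^{m-1}|\Pi W_{m-1}|^2
=(m+1)(r-m)^2t_{m-1}.
\end{equation}

\textbf{Step (3)}: the lower bound. The symmetry of $B_m$ gives
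\[
\ip{\partial_iW_{m,k}}{\partial_kW_{m,i}}
=|B_m|^2+2\ip{\partial_iW_{m,k}}{\partial_{y_k}W_{m+1,i}}-T(W_{m+1}).
\]
We integrate the middle term by parts, using \eqref{eq:ELm} at level $m+1$:
\begin{align*}
\int_\Omega U^{m+1}\ip{\partial_iW_{m,k}}{\partial_{y_k}W_{m+1,i}}
&=(r-m-1)\int_\Omega U^m\ip{W_{m,k}}{\partial_{y_k}\Pi W_m}\\
&=(r-m-1)(m+1)t_m .
\end{align*}
For $m=r-1$ both sides vanish. By \eqref{eq:Tbound} at level $m+1$,
\[
\int_\Omega U^{m+1}T(W_{m+1})\leq(m+1)t_{m+1}
+\int_\Omega U^{m+1}\frac{|g_{m+1}|^2}{n+m}.
\]
By \eqref{eq:split},
\[
\int_\Omega U^m|W_m|^2=t_m+\int_\Omega U^m|W_m^\circ|^2 .
\]
Combining the last four formulas yields
\[
\frac{L_m}{m+1}\geq\mathfrak d_m+\bigl(2(r-m)-1\bigr)t_m-t_{m+1}.
\]
Compare this with \eqref{eq:L0} and \eqref{eq:Lm}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:ladder}]
By Lemma~\ref{lem:recursion}, $t_0\leq F_\eta/r$. Since $\omega^{(1)}(x)\in E_1$
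and $\partial_i\omega=\partial_{y_i}\omega^{(1)}$, \eqref{eq:EL0} gives
\begin{equation}\label{eq:pairing}
\|\omega\|_\Sigma^2=\int_\Omega\ip{W_{0,i}}{\partial_i\omega}
=\int_\Omega\ip{\Pi W_0}{\omega^{(1)}} .
\end{equation}
As $|\omega^{(1)}|=|\nabla\omega|$, it follows that
\[
\|\omega\|_\Sigma^4\leq t_0\|\nabla\omega\|_\Omega^2
\leq\frac{F_\eta}r\|\nabla\omega\|_\Omega^2 .
\]
Finally, $F_\eta\to\|\omega\|_\Sigma^2$ as $\eta\to0$.
\end{proof}

\section{The equality case}\label{sec:equality}

We complete the proof of Theorem~\ref{thm:ladder}. The geometry enters through
the following observation.

\begin{lemma}\label{lem:affine}
If a nonconstant affine function $\ell$ satisfies $\partial_\nu\ell=\ell$ on
$\Sigma$, then $\Omega$ is a unit ball.
\end{lemma}

\begin{proof}
Normalize $|\nabla\ell|=1$. At a maximum point and a minimum point of $\ell$ on
$\Sigma$, we have $\nu=\nabla\ell$ and $\nu=-\nabla\ell$, respectively. Hence
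$\ell=1$ and $\ell=-1$ there, and the two points are at distance at least $2$. By
(O), both points lie in every $\overline{B_z}$. So every $B_z$ is centered at
their midpoint.
\end{proof}

\begin{proof}[Proof of the equality statement in Theorem~\ref{thm:ladder}]
Assume that $r\|\omega\|_\Sigma^2=\|\nabla\omega\|_\Omega^2>0$. We let
$\eta\to0$ in the construction of Section~\ref{sec:ladder}. Note that $U\to V$
uniformly, and that $V>0$ in $\Omega$.

\textbf{Step (1)}: the defects tend to zero. By \eqref{eq:pairing},
\[
\Big\|\Pi W_0-\frac1r\omega^{(1)}\Big\|_\Omega^2=t_0-\frac1r\|\omega\|_\Sigma^2 .
\]
Thus $\|\omega\|_\Sigma^2\leq rt_0\leq F_\eta$, and $F_\eta-rt_0\to0$. By
Lemma~\ref{lem:recursion}, all $t_m$ remain bounded and all $\mathfrak d_m$ tend
to zero. In particular $W_0\to\nabla\omega/r$ in $L^2(\Omega)$.

By \eqref{eq:split}, each $W_m$ is bounded in $L^2_{\rm loc}(\Omega)$. Also
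$W_m^\circ\to0$ in $L^2_{\rm loc}$, and therefore
$g_{m+1}=g(W_{m+1}^\circ)\to0$. Since $\Xi_m\to0$ in $L^1_{\rm loc}$, the
definition of $\Xi_m$ shows that $B_m\to0$ in $L^2_{\rm loc}$.

\textbf{Step (2)}: $\omega$ is a polynomial. Pass to weak limits
$\overline W_m$ along a subsequence. In the sense of distributions,
\[
\overline W_0=\frac1r\nabla\omega,\qquad
\partial_{y_i}\overline W_{m+1,k}=\partial_i\overline W_{m,k},\qquad
\overline W_r=0 .
\]
A homogeneous polynomial of positive degree is determined by its gradient. By
induction,
\[
\overline W_{m,k}=\frac1r(\partial_k\omega)^{(m)}=\frac1r\partial_k\omega^{(m)},
\qquad0\leq m\leq r .
\]
The case $m=r$ shows that $\omega$ is a polynomial of degree at most $r$. By
\eqref{eq:orth}, $\omega\notin E_{<r}$, so the degree is exactly $r$. Hence
$\ell:=\omega^{(r-1)}$ is a nonconstant affine map from $\R^n$ to $E_{r-1}$.

\textbf{Step (3)}: the boundary relation. If $r=1$, the weak form of
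\eqref{eq:EL0} passes to the limit. It gives $\partial_\nu\omega=\omega$ on
$\Sigma$.

If $r\geq2$, we pass to the limit in \eqref{eq:ELm} with $m=r-1$. The field
$\overline W_{r-1}=\nabla\ell/r$ is constant, and
$\Pi\overline W_{r-2}=(r-1)\ell/r$. In the collar $\mathcal C$ we obtain
$\partial_iV\,\partial_i\ell=-\ell$. By \eqref{eq:Vboundary},
$\partial_\nu\ell=\ell$ on $\Sigma$.

In both cases, Lemma~\ref{lem:affine} applies to a nonconstant component of
$\ell$.
\end{proof}

\part{Lower bounds}

In this part $\Omega$ is convex and all $\kappa_j\geq1$. Equality is trivial for
a unit ball, so \emph{we assume that $\Omega$ is not a unit ball} and prove strict
inequalities.

\section{The Hodge Laplacian}\label{sec:Hodge}

\begin{notation}
For $1\leq p\leq n-1$, let $A_p(\Sigma)$ be the Hodge Laplacian restricted to the
exact $p$-forms on $\Sigma$. Let $J:\Sigma\to\R^n$ be the inclusion, let $\delta$
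be the codifferential of $\Sigma$, and put
\[
\Lambda_{p,r}:=(r+p)(r+n-p),\qquad r\geq0 .
\]
\end{notation}

We use four standard facts.
\begin{enumerate}
\item[(H1)] The positive spectrum on $p$-forms is the union, with multiplicities,
of the spectra of $A_p$ and $A_{p+1}$. Here $A_0$ and $A_n$ are omitted.
\item[(H2)] The eigenvalues of $A_p(\Sp)$ are the numbers $\Lambda_{p,r}$, and
$J^*$ maps $E_r^p$ isomorphically onto the corresponding eigenspace
\cite{GM,IT}.
\item[(H3)] Every smooth exact $p$-form on $\Sigma$ equals $J^*\omega$ for some
closed and coclosed $p$-form $\omega$ that is smooth on $\overline\Omega$
\cite[Chapter~3]{Sch}.
\item[(H4)] Let $\omega$ be closed and coclosed, and put $\theta=J^*\omega$ and
$\zeta=\iota_\nu\omega$. In a principal frame $e_1,\ldots,e_{n-1}$, the Reilly
formula for forms \cite[Theorem~3]{RS} reads
\begin{equation}\label{eq:Reilly}
2\int_\Sigma\ip{\zeta}{\delta\theta}=\|\nabla\omega\|_\Omega^2
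+\int_\Sigma\sum_j\kappa_j\bigl(|\iota_j\theta|^2+|e_j\wedge\zeta|^2\bigr).
\end{equation}
\end{enumerate}

The next lemma handles equality at the lowest threshold, where
Theorem~\ref{thm:ladder} is not used.

\begin{lemma}\label{lem:constant}
Let $\omega\neq0$ be a constant $p$-form, $1\leq p\leq n-1$. Suppose that
$\iota_j\theta=0$ and $e_j\wedge\zeta=0$ whenever $\kappa_j>1$. Then all
principal curvatures are identically $1$.
\end{lemma}

\begin{proof}
Let $\mathfrak g\subset\mathfrak{so}(n)=\Lambda^2\R^n$ be the Lie algebra of the
stabilizer of $\omega$. Since $1\leq p\leq n-1$, it is a proper subalgebra. Up to
sign, $e_j\wedge\nu$ maps $\omega$ to $\nu\wedge\iota_j\theta-e_j\wedge\zeta$.
Hence $e_j\wedge\nu\in\mathfrak g$ whenever $\kappa_j>1$.

The center map $c(z)=z-\nu(z)$ satisfies $dc(e_j)=(1-\kappa_j)e_j$. So the
$\Lambda^2\R^n$-valued one-form $\nu\wedge dc$ on $\Sigma$ takes values in the
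fixed subspace $\mathfrak g$. The same is true of its exterior derivative, whose
value on $(e_i,e_j)$ is
\[
\bigl(\kappa_i(1-\kappa_j)+\kappa_j(1-\kappa_i)\bigr)\,e_i\wedge e_j .
\]
Suppose that $\kappa_1>1$ at some point. There the coefficient is negative for
$i=1$ and every $j\geq2$. Thus $\mathfrak g$ contains $e_1\wedge\nu$ and all
$e_1\wedge e_j$. These generate $\mathfrak{so}(n)$, a contradiction.
\end{proof}

\begin{prop}\label{prop:Hodge}
For $1\leq p\leq n-1$ and $r\geq0$,
\[
\cN_{A_p(\Sigma)}(\Lambda_{p,r})\leq\dim E^p_{<r}
=N^<_{A_p(\Sp)}(\Lambda_{p,r}).
\]
\end{prop}

\begin{proof}
The equality is (H2). Suppose that the inequality fails.

\textbf{Step (1)}. Let $\mathcal V$ be the span of the exact eigenforms with
eigenvalue at most $\Lambda_{p,r}$. Extending a basis by (H3), we obtain a linear
map $\theta\mapsto\omega$ on $\mathcal V$. Since
$\dim\mathcal V>\dim E_{<r}^p$, some nonzero $\theta\in\mathcal V$ has an
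extension $\omega$ satisfying \eqref{eq:orth}. As $d\theta=0$,
\begin{equation}\label{eq:low}
\|\delta\theta\|_\Sigma^2\leq\Lambda_{p,r}\|\theta\|_\Sigma^2 .
\end{equation}

\textbf{Step (2)}. On $\Sigma$ we have $|\omega|^2=|\theta|^2+|\zeta|^2$ and
\[
\sum_j|\iota_j\theta|^2=p|\theta|^2,\qquad
\sum_j|e_j\wedge\zeta|^2=(n-p)|\zeta|^2 .
\]
Inequality \eqref{eq:ladder} holds by Proposition~\ref{prop:systems}(c) when
$r\geq1$, and trivially when $r=0$. Combining it with \eqref{eq:Reilly} gives
\begin{align*}
2\|\zeta\|_\Sigma\|\delta\theta\|_\Sigma
&\geq\|\nabla\omega\|_\Omega^2
+\int_\Sigma\sum_j\kappa_j\bigl(|\iota_j\theta|^2+|e_j\wedge\zeta|^2\bigr)\\
&\geq(r+p)\|\theta\|_\Sigma^2+(r+n-p)\|\zeta\|_\Sigma^2\\
&\geq2\sqrt{\Lambda_{p,r}}\,\|\theta\|_\Sigma\|\zeta\|_\Sigma .
\end{align*}
By \eqref{eq:low}, equality holds throughout.

\textbf{Step (3)}. If $r\geq1$, then equality holds in \eqref{eq:ladder}, and
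$\Omega$ is a unit ball by Theorem~\ref{thm:ladder}. If $r=0$, then
$\nabla\omega=0$, and equality in the curvature term is the hypothesis of
Lemma~\ref{lem:constant}. Again $\Omega$ is a unit ball. Both cases contradict
the standing assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:Hodge} and the last assertion of Lemma~\ref{lem:count},
\[
\cN_{A_p(\Sigma)}(\Lambda)\leq N^<_{A_p(\Sp)}(\Lambda)\qquad
\text{for all }\Lambda>0 .
\]
The manifolds $\Sigma$ and $\Sp$ have the same Betti numbers. By (H1), the same
inequality therefore holds for the full Hodge Laplacians in every degree.
Lemma~\ref{lem:count} gives $\lambda_j^p(\Sigma)>\lambda_j^p(\Sp)$ whenever the
right side is positive.
\end{proof}

\section{The Steklov and Dirac spectra}\label{sec:SD}

\begin{proof}[Proof of Theorem~\ref{thm:SD}]
\textbf{Step (1)}: the Steklov problem. Use the system of
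Proposition~\ref{prop:systems}(a). The Steklov eigenvalues of $\mathbb B^n$ are
the integers $r\geq0$, with multiplicity $\dim E_r$.

Let $r\geq1$, and suppose that $\Omega$ has more than $\dim E_{<r}$ Steklov
eigenvalues in $[0,r]$. Then some nonzero combination $u$ of the corresponding
harmonic functions satisfies \eqref{eq:orth} and
$\|\nabla u\|_\Omega^2\leq r\|u\|_\Sigma^2$. By Theorem~\ref{thm:ladder},
$\Omega$ is a unit ball, a contradiction. Lemma~\ref{lem:count} now gives strict
inequality in \eqref{eq:Steklov}.

\textbf{Step (2)}: the boundary Dirac operator. Use the system of
Proposition~\ref{prop:systems}(b). On $E_0$-valued functions on $\Sigma$,
consider
\[
\mathbf D:=\nu\cdot\sum_{j=1}^{n-1}e_j\cdot\partial_{e_j}+\frac H2 .
\]
We recall the following facts from \cite{HMZ}. The operator $\mathbf D$ is
self-adjoint and anticommutes with $\nu\cdot$. It is equivalent to $D_\Sigma$ if
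$\dim\Sigma$ is even, and to $D_\Sigma\oplus(-D_\Sigma)$ if $\dim\Sigma$ is odd.
Its kernel is trivial, since $\Sigma$ has positive scalar curvature. It is
therefore enough to compare the positive spectra of $\mathbf D$.

Let $\pi_+$ be the positive spectral projection. Since $H>0$, every smooth
$\varphi=\pi_+\varphi$ equals $\pi_+(\psi|_\Sigma)$ for a unique smooth solution
of $\cD\psi=0$ on $\overline\Omega$ \cite{HMZ}. For such a solution,
$\mathbf D\psi=\partial_\nu\psi+\frac H2\psi$, and hence
\begin{equation}\label{eq:spinReilly}
\int_\Sigma\ip{\mathbf D\psi}{\psi}=\|\nabla\psi\|_\Omega^2
+\frac12\int_\Sigma H|\psi|^2 .
\end{equation}
On the unit sphere, $L^2=\bigoplus_r(E_r\oplus\nu\cdot E_r)$ by the Fischer
decomposition \cite{DSS}. So the positive eigenvalues of $\mathbf D$ on $\Sp$ are
$\xi_r:=r+\frac{n-1}2$, with eigenspaces $E_r$.

\textbf{Step (3)}: counting. Let $r\geq0$. Suppose that the eigenspinors on
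$\Sigma$ with eigenvalue in $(0,\xi_r]$ span a space of real dimension greater
than $\dim E_{<r}$. Then this space contains some $\varphi\neq0$ whose solution
$\psi$ satisfies \eqref{eq:orth}. By \eqref{eq:spinReilly} and
\eqref{eq:ladder},
\[
\xi_r\|\psi\|_\Sigma^2\geq\xi_r\|\varphi\|_\Sigma^2
\geq\int_\Sigma\ip{\mathbf D\varphi}{\varphi}
\geq\int_\Sigma\ip{\mathbf D\psi}{\psi}\geq\xi_r\|\psi\|_\Sigma^2 .
\]
Thus equality holds throughout. If $r\geq1$, Theorem~\ref{thm:ladder} shows that
$\Omega$ is a unit ball. If $r=0$, then $\psi$ is constant and $H=n-1$, so all
$\kappa_j=1$. Both cases are excluded, and Lemma~\ref{lem:count} gives strict
inequality in \eqref{eq:Dirac}.
\end{proof}

\part{Upper bounds and harmonic functions}

\section{The reverse ladder}\label{sec:upper}

In this section (I) holds, and $\Omega$ need not be convex. No dual problem is
needed, because the polynomials themselves are test fields. We take $V_\eta$ from
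Lemma~\ref{lem:weight}, and put $S:=-\nabla^2V_\eta\leq(1+\eta)I$.

\begin{lemma}\label{lem:reverse}
If $P$ is a vector-valued harmonic polynomial of degree at most $r$, then
\[
\int_\Omega V_\eta|\nabla P|^2\leq(1+\eta)\,r\,\|P\|_\Omega^2 .
\]
\end{lemma}

\begin{proof}
Let $\nabla^mP$ be the full tensor of $m$-th derivatives. Put
\[
I_m:=\int_\Omega V_\eta^m|\nabla^mP|^2,\qquad
K_m:=\int_\Omega V_\eta^{m-1}\bigl|\partial_iV_\eta\,\partial_i\nabla^{m-1}P\bigr|^2
\quad(m\geq1).
\]
The field $W_i=\partial_i\nabla^{m-1}P$ has zero divergence, and
$\partial_iW_k$ is symmetric. Apply Lemma~\ref{lem:Bochner} with
$\varpi=V_\eta^{m+1}$. The boundary terms vanish, and we obtain
\[
m(m+1)K_m\leq I_{m+1}+(1+\eta)(m+1)I_m .
\]
One integration by parts gives
\[
I_m=-m\int_\Omega V_\eta^{m-1}\ip{\nabla^{m-1}P}{\partial_iV_\eta\,W_i},
\]
so $I_m^2\leq m^2I_{m-1}K_m$. Hence
\[
I_m^2\leq\frac m{m+1}\,I_{m-1}\bigl(I_{m+1}+(1+\eta)(m+1)I_m\bigr).
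\]
Since $I_{r+1}=0$, downward induction yields
$I_m\leq(1+\eta)\,m(r+1-m)I_{m-1}$ for $1\leq m\leq r+1$. Take $m=1$.
\end{proof}

\begin{prop}\label{prop:reverse}
Let $1\leq p\leq n-1$ and $0\neq P\in E^p_{<r+1}$. Then
\begin{equation}\label{eq:traces}
\|\iota_\nu P\|_\Sigma^2\leq(r+p)\|P\|_\Omega^2,\qquad
\|J^*P\|_\Sigma^2\leq(r+n-p)\|P\|_\Omega^2 .
\end{equation}
If both are equalities, then $\Omega$ is a unit ball.
\end{prop}

\begin{proof}
\textbf{Step (1)}. Since $\Delta|P|^2=2|\nabla P|^2$, Green's formula and
\eqref{eq:Vboundary} give
\begin{equation}\label{eq:Green}
\|P\|_\Sigma^2=\int_\Omega(\tr S)|P|^2+2\int_\Omega V_\eta|\nabla P|^2 .
\end{equation}
The stress tensor $\ip{\iota_iP}{\iota_kP}-\frac12|P|^2\delta_{ik}$ is
divergence-free, because $P$ is closed and coclosed. Testing it against
$\nabla V_\eta$ gives
\[
\|\iota_\nu P\|_\Sigma^2-\frac12\|P\|_\Sigma^2
=\int_\Omega\Big(S_{ik}\ip{\iota_iP}{\iota_kP}-\frac12(\tr S)|P|^2\Big).
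\]
Combining the two identities, we find
\begin{align*}
\|\iota_\nu P\|_\Sigma^2
&=\int_\Omega S_{ik}\ip{\iota_iP}{\iota_kP}+\int_\Omega V_\eta|\nabla P|^2,\\
\|J^*P\|_\Sigma^2
&=\int_\Omega S_{ik}\ip{e_i\wedge P}{e_k\wedge P}+\int_\Omega V_\eta|\nabla P|^2 .
\end{align*}
The two Gram matrices here are nonnegative, with traces $p|P|^2$ and
$(n-p)|P|^2$. Use $S\leq(1+\eta)I$ and Lemma~\ref{lem:reverse}, and let
$\eta\to0$. This proves \eqref{eq:traces}.

\textbf{Step (2)}. If both are equalities, then
$\|P\|_\Sigma^2=(2r+n)\|P\|_\Omega^2$. By \eqref{eq:Green} and
Lemma~\ref{lem:reverse},
\[
\int_\Omega\bigl((1+\eta)n-\tr S\bigr)|P|^2\leq\eta(2r+n)\|P\|_\Omega^2 .
\]
The integrand is nonnegative, and $S=-\nabla^2V$ on $\mathcal C$. Letting
$\eta\to0$, we obtain $\nabla^2V=-I$ on $\mathcal C$, since $P\neq0$ almost
everywhere. By \eqref{eq:Vboundary}, all $\kappa_j=1$. Hence $\Omega$ is a unit
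ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume that $\Omega$ is not a unit ball.

\textbf{Step (1)}: exact forms. Let $0\neq P\in E^p_{<r+1}$, and write $P=dR$ on
$\R^n$. The form $\theta=J^*P$ is exact on $\Sigma$. Since $*P$ is also exact on
$\R^n$, the form $\iota_\nu P$ is coexact on $\Sigma$. If $d\gamma=\theta$, then
$\gamma-J^*R$ is closed. Therefore
\[
\int_\Sigma\ip{\gamma}{\iota_\nu P}=\int_\Sigma\ip{J^*R}{\iota_\nu P}
=\|P\|_\Omega^2 .
\]
In particular $\theta\neq0$, as otherwise we could take $\gamma=0$. By the
Cauchy--Schwarz inequality and Proposition~\ref{prop:reverse},
\[
\sup_{d\gamma=\theta}\frac{\|\theta\|_\Sigma^2}{\|\gamma\|_\Sigma^2}
\leq\frac{\|J^*P\|_\Sigma^2\,\|\iota_\nu P\|_\Sigma^2}{\|P\|_\Omega^4}
<\Lambda_{p,r}.
\]
The left side is the quotient in the min--max principle for $A_p(\Sigma)$
\cite{Dod}. Hence
\[
N^<_{A_p(\Sigma)}(\Lambda_{p,r})\geq\dim E^p_{<r+1}
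=\cN_{A_p(\Sp)}(\Lambda_{p,r}),\qquad r\geq0 .
\]
It follows that $N^<_{A_p(\Sigma)}(\Lambda)\geq\cN_{A_p(\Sp)}(\Lambda)$ for all
$\Lambda>0$. The Betti numbers of $\Sigma$ are at least those of $\Sp$. By (H1),
the same inequality holds for the full Hodge Laplacians. Taking
$\Lambda=\lambda_j^p(\Sp)$ gives $\lambda_j^p(\Sigma)<\lambda_j^p(\Sp)$ whenever
the right side is positive. If the right side vanishes, so does the left.

\textbf{Step (2)}: the Steklov problem. Let $u$ be a harmonic polynomial of
degree at most $r\geq1$. Then $du\in E^1_{<r}$, and \eqref{eq:traces} gives
$\|\partial_\nu u\|_\Sigma^2\leq r\|\nabla u\|_\Omega^2$. Since
$\|\nabla u\|_\Omega^2=\int_\Sigma u\,\partial_\nu u$, we obtain
$\|\nabla u\|_\Omega^2\leq r\|u\|_\Sigma^2$. The min--max principle gives
$\sigma_j(\Omega)\leq\sigma_j(\mathbb B^n)$ for all $j$.
\end{proof}

\section{Harmonic functions of polynomial growth}\label{sec:Yau}

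We use the following result of Huang \cite[Theorem~1.6]{Hu}, in the form in which
it is quoted in \cite{LWX}.

\begin{theorem}[Huang]\label{thm:Huang}
Suppose that $M^n$ is complete and noncompact, has $\Ric\geq0$ and maximal volume
growth, and has only one tangent cone at infinity, the cone over $X$. Then
\[
\dim\mathscr H_k(M)\leq\cN_{-\Delta_X}\bigl(k(k+n-2)\bigr),\qquad k>0 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:Yau}]
If the cross-section $\Sigma$ is a unit sphere, then $M$ has the Euclidean
asymptotic volume ratio. The Bishop--Gromov theorem shows that $M$ is isometric
to $\R^n$.

Otherwise, Theorem~\ref{thm:main} with $p=0$ gives
$\lambda_j(\Sigma)>\lambda_j(\Sp)$ for all $j\geq1$. By Theorem~\ref{thm:Huang},
for every integer $k\geq1$,
\begin{align*}
\dim\mathscr H_k(M)&\leq\cN_{-\Delta_\Sigma}\bigl(k(k+n-2)\bigr)\\
&\leq N^<_{-\Delta_{\Sp}}\bigl(k(k+n-2)\bigr)=\dim\mathscr H_{k-1}(\R^n).
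\qedhere
\end{align*}
\end{proof}

\begin{remark}
Every hypersurface in Theorem~\ref{thm:main} occurs in Theorem~\ref{thm:Yau}. By
the Gauss equation, its curvature operator is at least $1$. Deruelle's theorem
\cite{De} then provides a complete expanding Ricci soliton with nonnegative
curvature operator that is asymptotic to the cone over it.
\end{remark}

\begin{thebibliography}{LWX26}

\bibitem[Ary26]{Ar} S. Aryan, \emph{Spectral obstructions to contracting
transport maps on curved spaces}, arXiv:2605.24705.

\bibitem[AHZ26]{AHZ} S. Aryan, B.-X. Han and Z.-N. Zhu, \emph{Contracting
transport maps on Riemannian manifolds}, arXiv:2607.27711.

\bibitem[Bla16]{Bl} W. Blaschke, \emph{Kreis und Kugel}, Veit, Leipzig, 1916.

\bibitem[CD82]{dCD} M. do Carmo and M. Dajczer, \emph{Riemannian metrics induced
by two immersions}, Proc. Amer. Math. Soc. \textbf{86} (1982), 115--119.

\bibitem[CM98]{CM} T. H. Colding and W. P. Minicozzi II, \emph{Weyl type bounds
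for harmonic functions}, Invent. Math. \textbf{131} (1998), 257--298.

\bibitem[DSS92]{DSS} R. Delanghe, F. Sommen and V. Sou\v cek, \emph{Clifford
algebra and spinor-valued functions}, Kluwer, Dordrecht, 1992.

\bibitem[Der16]{De} A. Deruelle, \emph{Smoothing out positively curved metric
cones by Ricci expanders}, Geom. Funct. Anal. \textbf{26} (2016), 188--249.

\bibitem[DGL26]{DGL} W. Ding, J. Ge and F. Li, \emph{A proof of the Simon
conjecture and curvature rigidities}, arXiv:2609.20180.

\bibitem[Dod82]{Dod} J. Dodziuk, \emph{Eigenvalues of the Laplacian on forms},
Proc. Amer. Math. Soc. \textbf{85} (1982), 437--443.

\bibitem[Don01]{Don} H. Donnelly, \emph{Harmonic functions on manifolds of
nonnegative Ricci curvature}, Internat. Math. Res. Notices (2001), 429--434.

\bibitem[Esc99]{Es} J. F. Escobar, \emph{An isoperimetric inequality and the
first Steklov eigenvalue}, J. Funct. Anal. \textbf{165} (1999), 101--116.

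\bibitem[GM75]{GM} S. Gallot and D. Meyer, \emph{Op\'erateur de courbure et
laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne}, J. Math.
Pures Appl. \textbf{54} (1975), 259--284.

\bibitem[HMZ01]{HMZ} O. Hijazi, S. Montiel and X. Zhang, \emph{Dirac operator on
embedded hypersurfaces}, Math. Res. Lett. \textbf{8} (2001), 195--208.

\bibitem[H\"or65]{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence
theorems for the $\bar\partial$ operator}, Acta Math. \textbf{113} (1965),
89--152.

\bibitem[Hua21]{Hu} X.-T. Huang, \emph{Harmonic functions with polynomial growth
on manifolds with nonnegative Ricci curvature}, arXiv:2109.07534.

\bibitem[IT78]{IT} A. Ikeda and Y. Taniguchi, \emph{Spectra and eigenforms of the
Laplacian on $S^n$ and $P^n(\mathbb C)$}, Osaka J. Math. \textbf{15} (1978),
515--546.

\bibitem[LWX26]{LWX} S. Lin, H. Wang and G. Xu, \emph{Eigenvalues on spheres},
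arXiv:2607.11544.

\bibitem[MM63]{MM} Y. Matsushima and S. Murakami, \emph{On vector bundle valued
harmonic forms and automorphic forms on symmetric Riemannian manifolds}, Ann. of
Math. \textbf{78} (1963), 365--416.

\bibitem[Mil18]{Mil} E. Milman, \emph{Spectral estimates, contractions and
hypercontractivity}, J. Spectr. Theory \textbf{8} (2018), 669--714.

\bibitem[Ngu14]{Ng} V. H. Nguyen, \emph{Dimensional variance inequalities of
Brascamp--Lieb type and a local approach to dimensional Pr\'ekopa's theorem}, J.
Funct. Anal. \textbf{266} (2014), 931--955.

\bibitem[OA26a]{OA1} OpenAI, \emph{A counterexample to integer-degree harmonic
dimension comparison}, preprint (2026), github.com/openai/math.

\bibitem[OA26b]{OA2} OpenAI, \emph{A three-dimensional counterexample to
integer-degree harmonic dimension comparison}, preprint (2026),
github.com/openai/math.

\bibitem[Pay70]{Pa} L. E. Payne, \emph{Some isoperimetric inequalities for
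harmonic functions}, SIAM J. Math. Anal. \textbf{1} (1970), 354--359.

\bibitem[QSW26]{QSW} Z. Qiu, P. Shi and R. Wu, \emph{Dirac eigenvalue
comparison}, arXiv:2611.15400.

\bibitem[RS11]{RS} S. Raulot and A. Savo, \emph{A Reilly formula and eigenvalue
estimates for differential forms}, J. Geom. Anal. \textbf{21} (2011), 620--640.

\bibitem[Sch95]{Sch} G. Schwarz, \emph{Hodge decomposition: a method for solving
boundary value problems}, Lecture Notes in Math. 1607, Springer, Berlin, 1995.

\bibitem[XX24]{XX} C. Xia and C. Xiong, \emph{Escobar's conjecture on a sharp
lower bound for the first nonzero Steklov eigenvalue}, Peking Math. J. \textbf{7}
(2024), 759--778.

\bibitem[Yau92]{Yau} S.-T. Yau, \emph{Open problems in geometry}, in: Chern, a
great geometer of the twentieth century, International Press, 1992, 275--319.

\end{thebibliography}
\end{document}
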